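\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\A}{\mathbf A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\Sym}{\mathrm{Sym}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The Gross--Prasad conjecture for arbitrary parameters]{On the global Gross--Prasad conjecture for cusp forms with arbitrary Arthur parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Bessel period of two cusp forms on orthogonal groups over a number field, in any corank and for arbitrary Arthur parameters. We prove that a nonzero period forces the parameters to be relevant and the associated $L$-value to be nonzero, as predicted by the non-tempered conjecture of Gan, Gross and Prasad. For relevant parameters we express the square of the period as the product of this $L$-value, an explicit power of $2$, and purely local factors. The $L$-value is therefore the only global obstruction to the nonvanishing of the period.
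\end{abstract}
\maketitle

\section*{Introduction}

The conjecture of Gross and Prasad \cite{GP,GGP1} relates the restriction of a cusp form from an orthogonal group to a smaller one with a central value of a tensor product $L$-function. B\"ocherer, Furusawa and Schulze-Pillot \cite{BFS} computed the period for Yoshida liftings. They found its square to be a quotient of $L$-values times a constant depending only on weights and levels, and they asked for such an identity for every Siegel eigenform of degree two. For tempered representations a general formula was later conjectured by Ichino and Ikeda \cite{II} and by Liu \cite{Liu}.

Not every cusp form is tempered. It is already observed in \cite{BFS} that the diagonal restriction of a Saito--Kurokawa lifting is orthogonal to a product $f_1(z_1)f_2(z_2)$ of eigenforms unless $f_1=f_2$. Gan, Gross and Prasad \cite[Conjecture 9.1]{GGP2} have proposed the general law behind this. A nonzero period should force the Arthur parameters $M,N$ of the two representations to satisfy a combinatorial condition called relevance. For relevant parameters its nonvanishing should be governed by local conditions and by the value at $s=0$ of
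$$L(M,N,s)=\frac{L(s+\frac12,M\times N)}{L(s+1,M,\Sym^2)\,L(s+1,N,\wedge^2)}.$$

For generic parameters, the implication from the period to the $L$-value is due to Ginzburg, Jiang and Rallis \cite{GJR} and to Jiang and Zhang \cite{JZ}. The converse and the exact formula are known in low rank and in special families, see for example \cite{GI,FM,LM,LMM}; Mao and Wan \cite{MaW} have recently set up a relative trace formula for the problem. The known non-tempered cases are families that can be reached by theta correspondences \cite{Ic,GG,HK,BT}.

In this article we treat all pairs $\pi,\sigma$ of cuspidal representations, without conditions on the corank, the Witt indices, the ramification or the parameters. We prove three things.

First, if the period $\cP$ is nonzero, then $(M,N)$ is relevant and $L(M,N,0)\neq0$ (Theorem \ref{necessity}). For cusp forms this is one half of the conjecture of \cite{GGP2}. Secondly, for relevant parameters the period is nonzero on some cuspidal realization of $\pi$ if and only if $L(M,N,0)\ne0$ and a local condition holds at each ramified or infinite place (Theorem \ref{criterion}). Thirdly, we have the formula (Theorem \ref{formula})
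$$\sum|\cP(\varphi,\varphi')|^2=2^{1-\beta}\,|\cL(M,N)|\prod_{v\in S}\alpha_v(\varphi_v,\varphi'_v).$$
Here the sum runs over the realizations of $\pi$, the number $\cL(M,N)$ is $L(M,N,0)$ up to $\epsilon$-factors, $\beta$ counts the unmatched tempered summands of $M$ and $N$, and $\alpha_v$ depends only on the data at $v$.

For the proof we lengthen every summand of $N$ by two, by taking residues of Eisenstein series, and then descend twice. The double descent is computed once from a constant term, and once by decomposing the first descent. In the second computation the period enters twice. The descent and the exchange of roots are due to Ginzburg, Rallis and Soudry \cite{GRS}, and the descent with a cuspidal twist to Jiang and Zhang \cite{JZ}. The idea of obtaining a period formula by computing a descent in two ways is that of Lapid and Mao \cite{LM}. The lengthening of summands by residues was studied by M\oe glin \cite{Moe}. The main new difficulty is that, for non-tempered parameters, poles of Eisenstein series interact with central zeros and with local poles, and a cusp form might be isomorphic to a residue. We settle these points by global arguments, which need neither a multiplicity formula nor the structure of local packets.

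Two local questions remain open. We do not show that our local condition is equivalent to the existence of a local invariant form, which is the condition proposed in \cite{GGP2}. Nor do we identify $\alpha_v$ with an integral of matrix coefficients in the tempered case. Apart from the standard theory of Eisenstein series we use the two results stated as (A) and (B) in Section 1.

\section{Bessel periods and Rankin--Selberg integrals}

Let $F$ be a number field, $\A$ its ring of adeles and $\psi$ a nontrivial character of $F\backslash\A$. For a quadratic space $U$ we put $G_U=\mathrm O(U)$, and $\mathbf H$ is the hyperbolic plane. Parabolic subgroups are stabilizers of isotropic flags. Induction and constant terms are normalized, and automorphic forms are smooth. On $G_U(\A)$ we use a product measure that gives almost all maximal compact subgroups $K_v$ volume $1$; unipotent groups carry the self-dual measures. The letter $S$ denotes a finite set of places outside of which all data are unramified, and we identify $\Pi_S$ with the $K^S$-fixed vectors of $\Pi$.

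We write $x\wedge y$ for the map $z\mapsto(y,z)x-(x,z)y$ and identify unipotent groups with their Lie algebras. Suppose that $U=U'\oplus Fw\oplus(E\oplus E^*)$, where $E,E^*$ are isotropic with dual bases $e_i,e_i^*$ $(1\le i\le\ell)$. The elements $e_i\wedge z$, with $z$ orthogonal to $e_j,e_j^*$ for $j\le i$, span a unipotent group. It has the character
$$e_i\wedge z\mapsto\psi((z,e_{i+1})),\qquad e_{\ell+1}=w.$$
The corresponding Fourier coefficient of a form $\varphi$ on $G_U$ is a function $D\varphi$ on $G_{U'}(F)\backslash G_{U'}(\A)$, the \emph{descent} of $\varphi$.

Let $W\neq0,\mathbf H$ have even dimension, and let $V$ be Witt equivalent to the sum of $W$ and a line. The larger of $V,W$ then arises from the smaller one as above. For irreducible cuspidal representations $\pi$ of $G_V$ and $\sigma$ of $G_W$, the period $\cP(\varphi,\varphi')$ is $\langle D\varphi,\varphi'\rangle$ or $\langle\varphi,D\varphi'\rangle$, according to which space is larger. Locally there is at most one form with this equivariance, up to scalars \cite{AGRS,GGP1,JSZ}.

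For a unitary cuspidal representation $\tau$ of $GL_d$ we put $\tau^s=\tau|\det|^s$. A \emph{block} $\tau[n]$, with $\tau$ self-dual, is the isobaric sum of the $\tau^j$ for $j=\frac{1-n}2,\dots,\frac{n-1}2$, and $\tau[0]=0$. A \emph{parameter} for $G_U$ is a sum of distinct blocks, all symplectic if $\dim U$ is odd and all orthogonal if it is even. $L$-functions without a superscript are complete.

\medskip
(A) \emph{Every irreducible square integrable automorphic representation of $G_U$, $U\ne\mathbf H$, has at almost all places the Satake parameters of a unique parameter. For odd $\dim U$ the parameter determines the infinitesimal character.}
\medskip

See \cite{Ar,CZ,Is,Shin}, together with \cite{AGIKMS,HD}. The multiplicity of $\rho[2y+1]$ in a parameter is that of $\rho^y$ minus that of $\rho^{y+1}$. Hence for two parameters and $y>0$,
\begin{equation}\label{step}
\Psi'=\Psi+\rho^y+(\rho^\vee)^{-y}\ \Longrightarrow\ \Psi'=\Psi-\rho[2y-1]+\rho[2y+1].
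\end{equation}
In particular $\Psi$ then contains $\rho[2y-1]$ and does not contain $\rho[2y+1]$.

Let $M,N$ be the parameters of $\pi,\sigma$. They are \emph{relevant} if
$$M=\sum_{i\in I}\tau_i[m_i],\qquad N=\sum_{i\in I}\tau_i[n_i],\qquad m_i-n_i=\pm1,\quad m_i,n_i\ge0 .$$
This expression is unique, since a longest block $\tau[h]$ can only be matched with $\tau[h-1]$. We write $I=I_+\cup I_-$ according to the sign and call $h_i=\max(m_i,n_i)$ the height of $i$. Let $\beta$ be the number of indices of height $1$. We put
\begin{equation}\label{Lvalue}
\cL(M,N)=\frac{\prod_{i\in I_+,\,j\in I_-}L(\frac{h_i-h_j+1}2,\tau_i\times\tau_j)}
{\prod_{I_+}L(h_i,\tau_i,\Sym^2)\prod_{I_-}L(h_j,\tau_j,\wedge^2)\prod_{\{a,b\}}L(\frac{h_a+h_b}2,\tau_a\times\tau_b)},
\end{equation}
where $\{a,b\}$ runs over the two-element subsets of $I_+$ and of $I_-$. No factor has a pole, because the blocks are distinct and of the prescribed type. The value is zero exactly when $L(\frac12,\tau_i\times\tau_j)=0$ for some $i\in I_+$, $j\in I_-$ of equal height.

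To compare with \cite{GGP2}, consider the virtual sum
$$X=M|\cdot|^{1/2}-N=\sum_{I_+}\tau_i^{h_i/2}-\sum_{I_-}\tau_j^{(1-h_j)/2}.$$
Then $L(M,N,s)=L(s,N,\wedge^2)L(s+1,N,\wedge^2)^{-1}L(s,X,\Sym^2)^{-1}$. By the functional equations, $L(M,N,0)$ is $\pm\cL(M,N)$ times $\epsilon$-factors.

Given a point $x=(x_1,\dots,x_r)$, let $\cO$ be the ring of meromorphic germs at $x$ for which the limits $s_1\to x_1,\ \dots,\ s_r\to x_r$ exist in this order, each for generic values of the later variables. It is the ring of the lexicographic valuation. Limits and leading coefficients in several variables always refer to this valuation.

Let $(\Pi,\Pi')$ be $(\sigma,\pi)$ or $(\pi,\sigma)$, on spaces $U,U'$ and with parameters $\Psi,\Psi'$. Put $\mathsf r=\wedge^2$ in the first case and $\mathsf r=\Sym^2$ in the second. Let $E(f,s)$ be the Eisenstein series induced from $\tau_r^{s_r}\otimes\dots\otimes\tau_1^{s_1}\otimes\Pi$, for any self-dual cuspidal $\tau_i$ on $GL_{d_i}$. We abbreviate $L_{ai}(s)=L(s,\tau_a\times\tau_i)$.

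\medskip
(B) \emph{If $\dim U+2\sum d_i>\dim U'$, then for $\varphi'\in\Pi'$ and large $S$ we have $\langle DE(f,s),\varphi'\rangle=Z^S(s)Z_S(f,\varphi',s)$, where}
\begin{multline}\label{RS}
Z^S(s)=\prod_i\frac{L^S(\frac12+s_i,\tau_i\times\Psi')}{L^S(1+s_i,\tau_i\times\Psi)\,L^S(1+2s_i,\tau_i,\mathsf r)}\\
\times\prod_{a<i}\frac1{L^S_{ai}(1+s_i+s_a)\,L^S_{ai}(1+s_i-s_a)} .
\end{multline}
\emph{The factor $Z_S$ is an integral over $F_S$ of the period of a Whittaker coefficient of $f$ against a translate of $\varphi'$, and so it is a product of local integrals. If $\cP\neq0$, the data can be chosen so that $Z_S$ is holomorphic and nonzero at any given point.}
\medskip

These integrals go back to \cite{GPSR}. The statement is taken from \cite[Theorems 4.5, 4.7, 4.8 and Appendix A]{JZ}. There it is formulated for special orthogonal groups and for an isobaric sum with one variable. We pass to $\mathrm O(U)$ by averaging over the adelic group generated by a reflection of the smaller space, and to several variables by analytic continuation. The nonvanishing is obtained from data for which the integrand has compact support, so it is not affected. The unramified identity for split groups is in \cite{So}; for part of the non-split case \cite{JZ} refers to joint work with Soudry, and we use the theorem as stated there.

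\section{Residues of Eisenstein series}

We call a space of automorphic forms \emph{negative} if all its cuspidal exponents have the shape
$$\rho_1^{-y_1}\otimes\dots\otimes\rho_r^{-y_r}\otimes\Pi_0,\qquad y_i\geq\tfrac12,$$
with $\rho_i$ unitary. In even dimension $\Pi_0$ will always live on $G_W$. Negative forms are square integrable \cite[I.4.11]{MW2}. The Casimir operator acts semisimply on them, and since $y_i\ne0$ their constant terms contain no logarithms.

Let $c_{\rho,y}\varphi$ be the part of the constant term of $\varphi$ along a maximal parabolic subgroup that lies in $\rho^{-y}$ on the linear factor. For negative $\Pi$ its values on the orthogonal factor span a negative representation $C_{\rho,y}\Pi$, whose parameter is given by \eqref{step}.

We call an irreducible negative $\Pi$ \emph{tight} if the $\rho_i^{-y_i}$ in its cuspidal support are distinct and every $\rho_i[2y_i+1]$ is a block of $\Pi$. The summands of $C_{\rho,y}\Pi$ are then tight as well.

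\begin{lemma}\label{order}
If $\Pi$ is tight, every arrangement of its cuspidal support with $y_1\le\dots\le y_r$ occurs in its constant terms.
\end{lemma}

{\it Proof.} Suppose that an arrangement occurs in which $\rho^{-y}$ immediately precedes $\tau^{-x}$, with $y\geq x$. It suffices to show that the two can be interchanged. We cannot have $(\rho,y)=(\tau,x+1)$: the block $\tau[2x+1]$ is still present when $\rho^{-y}$ is removed, and \eqref{step} would produce it a second time.

So by \cite{MW1} no discrete representation of a general linear group has the cuspidal support $\{\tau^{-x},\rho^{-y}\}$. By \cite[Theorem 14]{Fr}, every form with this support is a sum of derivatives of Eisenstein series at the dominant point $\tau^{-x}\otimes\rho^{-y}$, where they are holomorphic. Such a form is determined by its constant term with that exponent. \qed

\medskip
Fix a self-dual $\tau$ and $x\in\frac12\mathbf Z$, $x>0$. Let $E(f,s)$ be induced from $\tau^s\otimes\Pi$ with $\Pi$ negative. Along the maximal parabolic subgroups, the part of its constant terms that is cuspidal on the linear factor is (see \cite[\S6]{BL})
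\begin{equation}\label{CT}
f_s+M(s)f_s+\sum_{\rho,y}E'\bigl(M'(s)c_{\rho,y}f,s\bigr).
\end{equation}
Here $M'(s)$ interchanges $\tau^s$ and $\rho^{-y}$, and $E'$ is the Eisenstein series on the orthogonal factor induced from $\tau^s\otimes C_{\rho,y}\Pi$. Since $x+y\ge1$, the operator $M'(s)$ is holomorphic at $x$, except for a simple pole if $\rho=\tau$ and $x=y=\frac12$ \cite{MW1}.

\begin{lemma}\label{pole}
Let $\delta$ be the multiplicity of $\tau^{-1/2}$ in the cuspidal support of $\Pi$ if $x=\frac12$, and $\delta=0$ otherwise. Then $(s-x)^{\delta+1}E(f,s)$ is holomorphic at $x$, and its value there is negative.
\end{lemma}

{\it Proof.} The term $f_s$ in \eqref{CT} is holomorphic. By induction on the rank, all polar coefficients of $(s-x)^\delta E(f,s)$ are therefore negative. The Casimir operator acts semisimply on them, while its eigenvalue on $E(f,s)$ has nonzero derivative at $x$. Hence the pole is at most simple. \qed

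\medskip
If $\tau^{-x}$ is not in the cuspidal support of $\Pi$, we write $R\Pi=R_{\tau,x}\Pi$ for the space of residues at $x$. We abbreviate $C=C_{\tau,x}$.

\begin{lemma}\label{RC}
Let $\Pi$ be tight.
\begin{itemize}
\item[a)] If $\tau^{-x}$ is not in its cuspidal support, then $CR\Pi\subset\Pi$, and $C_{\rho,y}R\Pi=RC_{\rho,y}\Pi$ for $(\rho,y)\ne(\tau,x)$.
\item[b)] If $\tau[2x+1]$ is a block of $\Pi$, then $RC\Pi\subset\Pi$.
\item[c)] Suppose in b) that $C\Pi$ is irreducible and $RC\Pi\neq0$. Then every tight representation isomorphic to $\Pi$ equals $R\Sigma$ for a tight $\Sigma\cong C\Pi$.
\end{itemize}
\end{lemma}

{\it Proof.} For $b\in\Pi$ let $\Pi_b\subset C_{\rho,y}\Pi$ be generated by the restriction of $c_{\rho,y}b$ to the Levi subgroup. The operator $M'(s)$ is an integral over elements $wu$, with $u$ in a space of matrices. Let $\bar u$ run over the unipotent radical opposite to the one defining $E'$. The map $(u,\bar u)\mapsto wu\bar u$ is an embedding into the flag variety. So there is a section $f_b$, spherical outside a large $S$, with
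$$f_{b,S}(wu\bar u)=\eta(u)\eta'(\bar u)\,t\otimes b .$$
Here $t\in\tau$ and the test functions $\eta,\eta'$ are arbitrary, and we take $\int\eta=1$.

On the orthogonal factor, $M'(s)c_{\rho,y}f_b$ equals
$$L^S(s+y,\tau\times\rho)\big/L^S(s+y+1,\tau\times\rho)$$
times the section that is supported on the open cell and has the values $\eta'(\bar u)\,t\otimes c_{\rho,y}b$ there. As $t,\eta',S$ vary, these sections generate the representation induced from $\tau^x\otimes\Pi_b$. For $(\rho,y)\neq(\tau,x)$ the quotient of $L$-functions is finite and nonzero at $x$. Taking residues in \eqref{CT} gives a).

In the situation of b), put $\delta=1$ if $x=\frac12$ and $\delta=0$ otherwise. The value of $(s-x)^{\delta+1}E(f,s)$ at $x$ is square integrable, so it vanishes by (A) and \eqref{step}. Hence
\begin{equation}\label{cancel}
\lim_{s\to x}(s-x)^{\delta+1}M(s)f=-\lim_{s\to x}(s-x)^{\delta+1}E'\bigl(M'(s)c_{\tau,x}f,s\bigr).
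\end{equation}
The left side has values in $\tau^{-x}\otimes\Pi$. The above quotient of $L$-functions now has a pole of exact order $\delta$. So the right sides for the sections $f_b$ generate $\tau^{-x}\otimes R\Pi_b$, which proves b).

Let $\iota:\Pi\to\Pi'$ be an isomorphism as in c). The operator $M(s)$ is defined by an integral and so commutes with $\iota$. By \eqref{cancel}, $R\Pi_b=0$ if and only if $R\Pi'_{\iota b}=0$. Write $C\Pi'=\Sigma_0\oplus\Sigma$, where $\Sigma_0$ is the largest subrepresentation killed by $R$. On the Levi subgroup, the $\Sigma$-component of $c_{\tau,x}\iota b$ is then not identically zero, and it vanishes whenever $c_{\tau,x}b$ does. We obtain an equivariant surjection $\tau\otimes C\Pi\to\tau\otimes\Sigma$ on $K$-finite vectors. Thus $\Sigma\cong C\Pi$, and $\Pi'=R\Sigma$ by b). \qed

\medskip
Let $J=\{1,\dots,r\}$ index distinct pairs $(\tau_i,x_i)$ with $x_1\ge\dots\ge x_r$. We put $R_J=R_r\cdots R_1$ and $C_J=C_1\cdots C_r$, where $R_i=R_{\tau_i,x_i}$ and $C_i=C_{\tau_i,x_i}$. Let $E_J(f,s)$ be the Eisenstein series in $r$ variables from Section 1, and put $\Delta_J=\prod_{i\in J}(s_i-x_i)$.

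\begin{corollary}\label{chain}
Let $\Pi$ be cuspidal and irreducible.
\begin{itemize}
\item[a)] For every holomorphic family $f$ the limit $e_J(f)$ of $\Delta_JE_J(f,s)$ exists, and these limits make up $R_J\Pi$.
\item[b)] If $R_J\Pi\neq0$, it is irreducible and tight, and $C_JR_J\Pi=\Pi$. Every tight representation isomorphic to it equals $R_J\Sigma$ for a tight $\Sigma\cong\Pi$.
\end{itemize}
\end{corollary}

{\it Proof.} Part a) follows from Lemma \ref{pole} by induction in stages. Tightness follows from \eqref{step}, because a later step cannot remove a block $\tau_i[2x_i+1]$. Put $\Pi'=R_{r-1}\cdots R_1\Pi$, which is irreducible by induction, and let $B$ be an irreducible summand of $R_r\Pi'$. Lemma \ref{order} gives $C_rB\ne0$. By Lemma \ref{RC} a) and b) we get $C_rB=\Pi'$ and $R_r\Pi'\subset B$. The last assertion follows by repeated use of Lemma \ref{RC} c). \qed

\medskip
The different summands of a constant term of $E_J$ have different Hecke eigenvalues at $s=x$. So each of them, multiplied by $\Delta_J$, has a limit, and this limit is the corresponding part of the constant term of $e_J(f)$.

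Assume now that $(M,N)$ is relevant. We take either $\Pi=\sigma$ and $x_i=\frac{n_i+1}2$, or $\Pi=\pi$ and $x_i=\frac{m_i+1}2$. We order $I$ by decreasing $x_i$, breaking ties in $I_-$ in the same way in both cases. For $J\subset I$ put $k_J=\sum_Jd_i$.

In the constant term of $E_J(f,s)$ along $GL_{k_J}\times G_U$, consider the summand in which every $s_i$ has changed its sign. Let $\cW_J(f,s)\in\Pi$ be its Whittaker coefficient on $GL_{k_J}$. The formulas of Gindikin--Karpelevich and Casselman--Shalika give
$$\cW_J(f,s)=\Gamma_J(s)\bigotimes_{v\in S}\Omega_{J,v}(f_v,s),$$
where $\Omega_{J,v}$ is the Jacquet integral over the open cell and
\begin{multline}\label{Gamma}
\Gamma_J(s)=\prod_{i\in J}\Bigl(\frac{L^S(2s_i,\tau_i,\mathsf r)}{L^S(1+2s_i,\tau_i,\mathsf r)}\prod_{a\in I}\frac{L^S_{ai}(1+s_i-x_a)}{L^S_{ai}(s_i+x_a)}\Bigr)\\
\times\prod_{a<i\text{ in }J}\frac{L^S_{ai}(s_i+s_a)}{L^S_{ai}(1+s_i+s_a)\,L^S_{ai}(1+s_i-s_a)} .
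\end{multline}
Put
$$Q_J(s)=\prod_{a\notin J,\ i\in J,\ a<i}L_{ai}(1+s_i-x_a).$$
For $a<i$ the quotient $L^S_{ai}(1+s_i-x_a)/L^S_{ai}(1+s_i-s_a)$ has limit $1$. Apart from these quotients and $Q^S_J$, all arguments in \eqref{Gamma} are $\ge1$ at $x$. Each $i$ contributes one simple pole: it comes from $a=i$ if $x_i>\frac12$, and from $L^S(2s_i,\tau_i,\mathsf r)$ if $x_i=\frac12$. Therefore
\begin{equation}\label{unit}
\Delta_J\Gamma_J\in Q_J^S\cdot\cO^\times .
\end{equation}

\begin{proposition}\label{exist}
\begin{itemize}
\item[a)] $R_I\Pi\neq0$.
\item[b)] For all $J$ and $v$ the limit $\omega_{J,v}(f_v)$ of $\Omega_{J,v}(f_v,s)/Q_{J,v}(s)$ exists.
\item[c)] $R_{I_-}\pi\neq0$ if and only if $\cL(M,N)\neq0$ and $\omega_{I_-,v}\ne0$ for all $v\in S$.
\end{itemize}
\end{proposition}

{\it Proof.} We have $Q_I=1$. Sections supported in the open cell make $\Omega_{I,v}$ a nonzero constant, so a) follows from \eqref{unit}. Taking such sections at all places but one, we see that $\Omega_{I,v}(f_v,s)$ has a limit for every holomorphic family $f_v$.

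For b), first induce in the order in which the indices outside $J$ stand to the left of those in $J$. A section supported in the open cell of this outer induction reduces the Jacquet integral to $\Omega_{J,v}(f_v,s)$. We pass to the standard order by normalized intertwining operators of general linear groups. They are evaluated at $z=s_a-s_i$ for the pairs in $Q_J$, and they are holomorphic there since $x_a\ge x_i$ \cite[I.10]{MW1}. Each of them multiplies the Jacquet integral by $L_{ai,v}(1+z)/L_{ai,v}(1-z)$, up to an exponential factor \cite{Sha}. The product of these factors is $Q_{J,v}^{-1}$ times a unit of $\cO$. This proves b).

For $J=I_-$ and $\Pi=\pi$ the function $Q_J$ is a product of factors of the numerator of \eqref{Lvalue}, up to functional equations, and it contains all the central ones. By \eqref{unit},
\begin{equation}\label{Wlimit}
\lim\Delta_J\cW_J(f,s)=c\,Q_J(x)\bigotimes_{v\in S}\omega_{J,v}(f_v),\qquad c\neq0 .
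\end{equation}
It remains to see that this limit is not identically zero when $R_J\pi\neq0$. By Corollary \ref{chain} b), the term of the longest Weyl element in the cuspidal constant term then has a nonzero limit. We obtain $\cW_J$ from this term by applying the Jacquet integrals of $GL_{k_J}(F_v)$, $v\in S$, and dividing by the unit $\prod_{a<i}L^S_{ai}(1+s_a-s_i)$. The exponents of the $\tau_{i,v}$ lie in $(-\frac12,\frac12)$, so $\tau_{r,v}^{-x_r}\times\dots\times\tau_{1,v}^{-x_1}$ is isomorphic to a standard module. A standard module maps injectively to its Whittaker model \cite{JS,Ja}. \qed

\medskip
Let $\mathbf J_v$ be induced from the $\tau_{j,v}^{h_j/2}$, $j\in I_-$, and $\pi_v$. Let $B_v$ be its quotient by the largest subrepresentation on which $\omega_{I_-,v}$ vanishes. This is a purely local object. If $R_{I_-}\pi$ is nonzero, then it is irreducible, and \eqref{Wlimit} shows that
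\begin{equation}\label{Blocal}
R_{I_-}\pi\cong\bigotimes_vB_v .
\end{equation}

\section{Necessary conditions for a nonzero period}

\begin{theorem}\label{necessity}
If $\cP$ is nonzero on $\pi\otimes\sigma$, then $(M,N)$ is relevant and $L(M,N,0)\neq0$. Moreover, the descent of $R_{I_+}\sigma$ is not orthogonal to $\pi$, and the descent of $R_{I_-}\pi$ is not orthogonal to $\sigma$.
\end{theorem}

{\it Proof.} We match the blocks in the order of decreasing length. Suppose that the pairs found so far have height $\geq h$, that all unmatched blocks have length $\le h$, and that $\tau[h]$ is unmatched. The argument is symmetric in $\pi$ and $\sigma$, so we assume that $\tau[h]$ belongs to $M$.

Let $J$ consist of the pairs already found whose longer block is in $M$, followed by $\tau[h]$, and put $x_i=h_i/2$. We apply (B) with $\Pi=\sigma$. If its inequality fails, we add trivial characters with generic variables at the end of the list.

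Consider the factors of \eqref{RS} that belong to $i\in J$.
\begin{itemize}
\item A matched pair $a\in J$ contributes $L^S_{ai}(1+s_i-x_a)$. For $a<i$ this cancels in the limit against $L^S_{ai}(1+s_i-s_a)$. For $a\ge i$ the argument is $\geq1$, and there is a pole only for $a=i$.
\item Any other matched pair $a$ contributes $L^S_{ai}(s_i+\frac{h_a+1}2)^{-1}$.
\item An unmatched block of $N$ contributes inverse factors with arguments $\ge\frac32$.
\item An unmatched block of $M$ contributes factors with arguments $\ge1$. There is a pole only if this block is $\tau[h]$ and $i$ is the last index.
\end{itemize}
Rankin--Selberg $L$-functions do not vanish for $\mathrm{Re}\,s\geq1$, so $\Delta_JZ^S$ is a unit of $\cO$. By (B) and Corollary \ref{chain} a) we get $R_J\sigma\neq0$.

If $h>1$, then \eqref{step} shows that $\tau[h-1]$ is a block of the representation reached before the last step. The blocks lengthened earlier and the other matched blocks of $N$ have length $\ge h$. So $\tau[h-1]$ is an unmatched block of $N$, and we match it with $\tau[h]$. If $h=1$ we match $\tau[1]$ with $\tau[0]$. This proves relevance.

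Now $k=k_I$ is even and positive, and $\dim V=\dim W+k_{I_+}-k_{I_-}+1$. Hence (B) applies to $(I_+,\sigma)$ and to $(I_-,\pi)$ without additional characters. The same count of poles gives the assertions on descents. In particular $R_{I_-}\pi\neq0$, and Proposition \ref{exist} c) gives $\cL(M,N)\ne0$. \qed

\begin{remark}
The first assertion also holds for special orthogonal groups. A cusp form on $\mathrm{SO}(U)$ extends to a cusp form on $\mathrm O(U)$ with the same parameter, and the period for $\mathrm{SO}$ is a finite sum of periods for $\mathrm O$.
\end{remark}

\section{Fourier coefficients of small representations}

In this section $U$ has even dimension, and $\Pi$ is an irreducible square integrable representation of $G_U$ with parameter $\sum\tau_i[\nu_i]$, all $\nu_i\ge1$. We put $k=k(\Pi)=\sum d_i=2q$.

At an unramified place the parameter is a sum of $k$ blocks $\chi[\nu]$ with characters $\chi$. We pair $\chi[\nu]$ with $\chi^{-1}[\nu]$. The remaining blocks have odd length, and $\chi$ is $1$ or the unramified quadratic character $\chi_0$. We also pair two such blocks when they have the same $\chi$. Each pair is the union of a segment and its dual. So $\Pi_v$ is a subquotient of
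\begin{equation}\label{ind}
\mathrm{Ind}\bigl(\chi_1\circ\det\otimes\dots\otimes\chi_{q'}\circ\det\otimes\Theta\bigr).
\end{equation}
If $U_v$ is split, then $q'=q$ and $\Theta$ is absent. Otherwise $q'=q-1$, and $\Theta=\Theta_{a,b}$ is spherical with parameter $\chi_0[2a+1]+1[2b+1]$.

\begin{lemma}\label{small}
Grade the Lie algebra of $G_U$ by a cocharacter. Let $\mathfrak n$ be the positive part, and let $\xi$ have degree $-1$. If $\xi^k\neq0$ on $U$, then the Fourier coefficient along $\mathfrak n$ defined by $\xi$ vanishes on $\Pi$.
\end{lemma}

{\it Proof.} Choose an unramified place where $U$ splits. By exactness of twisted Jacquet functors it suffices to treat \eqref{ind}. By Bruhat theory \cite{BZ}, an equivariant functional can exist only if $\xi$ is orthogonal to $\mathfrak n\cap\mathfrak q$ for some conjugate $\mathfrak q$ of the inducing parabolic subalgebra. Then some $\xi'\in\xi+\mathfrak n^\perp$ lies in the nilradical of $\mathfrak q$. This nilradical shifts a flag with $2q$ steps, so $\xi'^k=0$. But $\xi^k$ is the component of lowest degree of $\xi'^k$. \qed

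\medskip
We use the exchange of roots \cite[\S7.1]{GRS} in the following form. Let $x,x^*$ be a hyperbolic pair with orthogonal complement $U_1$. Let $\Phi$ have uniform moderate growth and be left invariant under the rational stabilizer of $x$. For $y\in U_1(F)$ let $\Phi_y$ be its Fourier coefficient for the character $x\wedge z\mapsto\psi((z,y))$ of $x\wedge U_1$.

Consider a unipotent group $\mathcal N=(x\wedge T)\mathcal N_1$, with $T\subset U_1$ and $\mathcal N_1\subset G_{U_1}$, and an automorphic character $\chi$ of $\mathcal N$. The $y$ that give the character $\chi$ on $x\wedge T$ form a coset $\cY$ of $T^\perp$. Let $\mathcal N_y$ be the stabilizer of $y$ in $\mathcal N_1$. Fourier expansion gives
\begin{equation}\label{row}
\Phi_{\mathcal N,\chi}(g)=\sum_{y\in \mathcal N_1(F)\backslash\cY}\ \int_{\mathcal N_y(\A)\backslash \mathcal N_1(\A)}(\Phi_y)_{\mathcal N_y,\chi}(ng)\chi^{-1}(n)\,dn .
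\end{equation}
If there is only one orbit, we replace $g$ by $(x\wedge z)g$ and invert the Fourier transform on $\cY(\A)$:
\begin{equation}\label{inverse}
(\Phi_y)_{\mathcal N_y,\chi}(g)=\int_{(U_1/T)(\A)}\Phi_{\mathcal N,\chi}\bigl((x\wedge z)g\bigr)\psi(-(z,y))\,dz .
\end{equation}
We call this an expansion along $x$. If $y$ is isotropic, it can be followed by an expansion along $y$.

The integrands decrease rapidly, because differentiation in one of the dual variables multiplies by a coordinate of the other. This argument applies to every continuous linear form with the same equivariance. For $K^S$-fixed vectors the integrands are supported on the integral points outside $S$, so the integrals reduce to integrals over $F_S$. In the transitive case the $p$-adic analogue is an isomorphism of twisted Jacquet modules.

Let $D$ be the descent to $U'$ with $\ell=q-1$. Let $X\subset U'$ be isotropic, and let $U_0'\subset U_0$ be the complements of $X\oplus X^*$ in $U'\subset U$. We denote constant terms along the stabilizers of $X$ by a subscript $X$.

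\begin{proposition}\label{commute}
For $\varphi\in\Pi$, the constant term $(D\varphi)_X$ is the integral over $(X^*\wedge E)(\A)$ of the descent of $\varphi_X$ from $U_0$ to $U_0'$. Conversely, this descent is an integral of $(D\varphi)_X$. The exponents on $GL(X)$ of $(D\varphi)_X$ are those of $\varphi_X$ increased by $\frac12$.
\end{proposition}

{\it Proof.} Let $\mathcal N$ be generated by the descent group of $U_0$ and by $X\wedge(X+e_1^\perp\cap U_0)$, with the character extended trivially. We expand along $e_1,\dots,e_\ell$. At the $i$-th step $\cY=e_{i+1}+X$, and $X\wedge e_{i+1}^*$ acts transitively on it (read $w$ for $e_{\ell+1}^*$). We arrive at $(D\varphi)_X$.

On the other hand, we can expand the coefficient along $\mathcal N$ in a Fourier series along the missing group $X\wedge e_1^*$. A nontrivial character gives a nilpotent element with a Jordan block of size $2\ell+3=k+1$, so it contributes nothing by Lemma \ref{small}. The trivial character gives the descent of $\varphi_X$. Now use \eqref{row} and \eqref{inverse}. The normalizations of the two constant terms differ by $|\det|^{\ell+1/2}$, and the integration contributes $|\det|^{-\ell}$. \qed

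\begin{lemma}\label{unram}
At an unramified place, every spherical irreducible quotient of the twisted Jacquet module $D(\Pi_v)$ has the Satake parameter of $\sum\tau_i[\nu_i-1]$.
\end{lemma}

{\it Proof.} The inducing character of $\Theta_{a,b}$ is regular. For each reducibility root, $\Theta_{a,b}$ is a subquotient of a representation induced from a character of the corresponding Levi subgroup of rank one. Hence $\Theta_{a,b}$ is not generic unless $a=b=0$. Its exponents are the shuffles of
$$(\chi_0|\cdot|^{-a},\dots,\chi_0|\cdot|^{-1})\quad\text{and}\quad(|\cdot|^{-b},\dots,|\cdot|^{-1}),$$
and the orthogonal parts of its Jacquet modules are again of the form $\Theta_{a',b'}$.

Let $\mu\otimes\Sigma$ be a constituent of a Jacquet module of \eqref{ind}, with $\Sigma$ generic. By the geometric lemma each segment is cut into three pieces. The lower piece and the dual of the upper piece go into $\mu$, and the middle piece goes into $\Sigma$. Genericity allows only middle pieces of length $\le1$ and only $\Theta_{0,0}$. So the space of $\Sigma$ has dimension $\le k$, with equality only if all middle pieces have length $1$. In that case, shifting $\mu$ by $\frac12$ and adding its dual gives every segment and its dual shortened by one. The same holds for the two blocks of $\Theta$.

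Now carry out the proof of Proposition \ref{commute} locally, with $X$ maximal isotropic in $U'_v$. Then $\dim U_0=k$, and the descent on $U_0$ is a Whittaker functor. The nontrivial characters of $X\wedge e_1^*$ contribute a module induced from the mirabolic subgroup of $GL(X)$. Its derivatives \cite{BZ} involve Whittaker functors on spaces of dimension $>k$, so it is zero. Thus all exponents of $D(\Pi_v)$ along the Borel subgroup have the asserted form. \qed

\medskip
Suppose finally that $U=W\oplus\mathbf H^k$. We choose in $\mathbf H^k$ a basis consisting of hyperbolic pairs $e_i,e_i^*$ $(i<q)$ and $u_i,u_i^*$ $(i\le q)$ and of two orthogonal vectors $w_0,w_1$ with $(w_0,w_0)=-(w_1,w_1)$. Let $V'$ be spanned by $W$, the $u_i,u_i^*$ and $w_1$. Let $D_1$ be the descent from $U$ to $V'$, with $e_q=w_0$, and let $D_2$ be the descent from $V'$ to $W$, with $u_{q+1}=w_1$. Let $\varepsilon$ be $1$ on $V'$ and $-1$ on its complement. We write $\cW(\varphi)$ for the Whittaker coefficient on $GL_k$ of the constant term of $\varphi$ along $GL_k\times G_W$.

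\begin{proposition}\label{double}
For $\varphi\in\Pi_S$ we have $D_2D_1\varphi=\Lambda(\varphi)+\Lambda(\varepsilon\varphi)$. Here $\Lambda(\varphi)$ is an iterated integral of translates of $\cW(\varphi)$ over unipotent groups over $F_S$, and these groups do not depend on $\Pi$.
\end{proposition}

{\it Proof.} Let $U_i$ be the complement of the $e_j,e_j^*,u_j,u_j^*$ with $j\le i$, and let $E_i$ be spanned by $e_1,\dots,e_i$. Let $\mathcal N$ be spanned by
$$e_i\wedge U_i,\quad u_i\wedge U_i,\quad e_i\wedge u_i\quad(i<q),\qquad u_q\wedge(W\oplus Fw_1).$$
It carries the character $e_i\wedge z\mapsto\psi((z,e_{i+1}))$, $u_i\wedge z\mapsto\psi((z,u_{i+1}))$. We expand the corresponding coefficient $\mathcal J(\varphi)$ in two ways.

First expand along $e_1,\dots,e_{q-1}$. At the $i$-th step $\cY=e_{i+1}+\langle u_1,\dots,u_i\rangle$, and the $u_j\wedge e_{i+1}^*$ with $j\le i$ act transitively (read $w_0$ for $e_q^*$). We arrive at $D_2D_1\varphi$. By \eqref{inverse}, this is an iterated integral of $\mathcal J$.

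Next expand along $u_1,\dots,u_q$. For $i<q$ we have $\cY=u_{i+1}+E_i$, and $E_i\wedge u_{i+1}^*$ acts transitively. For $i=q$ we have $\cY=w_1+Fw_0+E_{q-1}$, and the orbits are indexed by the coefficient of $w_0$. An anisotropic $y$ gives a Jordan block of size $k+1$ and contributes nothing. There remain the two vectors $w_\pm=w_1\pm w_0$. So $\mathcal J=\mathcal J_++\mathcal J_-$. Since $\varepsilon$ preserves $\mathcal N$ and its character, we have $\mathcal J_-(\varphi)=\mathcal J_+(\varepsilon\varphi)$.

In $\mathcal J_+$ the remaining group is spanned by the
$$e_j\wedge z,\qquad j\le i,\quad z\in W\oplus Fx\oplus\langle e_l,e_l^*:j<l\le i\rangle,$$
with $x=w_+$ and $i=q-1$. Its character is nontrivial on $e_i\wedge x$. We expand along $x$ and get $\cY=ce_i^*+W+E_i$ with $c\neq0$. The anisotropic vectors again contribute nothing. The isotropic ones form a single orbit under $e_i\wedge(W+E_{i-1})$. The stabilizer of $ce_i^*$ has the same shape as before, with $x=ce_i^*$ and $i-1$ in place of $i$.

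We continue until $i=0$. This is the $k$-th expansion, and in it $\cY=W$. Every $y\ne0$ gives a Jordan block of size $>k$, and $y=0$ gives $\cW(\varphi)$. So $\mathcal J_+$ is an iterated integral of $\cW$. We define $\Lambda$ by applying to $\mathcal J_+$ the integrations from the first part of the proof, whose domains are normalized by $\varepsilon$. \qed

\section{Computation of periods}

Let $(M,N)$ be relevant and put $x_i=\frac{n_i+1}2$. By Proposition \ref{exist} and Corollary \ref{chain}, the representation $A=R_I\sigma$ is nonzero and irreducible. Its parameter is $\sum\tau_i[n_i+2]$, so $k(A)=k_I$. We choose $w_1$ such that $V'\cong V\oplus\mathbf H^{k_{I_-}}$. On spaces of odd dimension, $R_j$ and $C_j$ will refer to the point $x_j-\frac12$. For $j\in I_-$ this is $h_j/2$, as before.

\begin{proposition}\label{structure}
The space $D_1(A)$ consists of square integrable automorphic forms. Each irreducible summand $B$ equals $R_J\pi'$ for some $J\subset I$ and some cuspidal $\pi'$ that has a nonzero period with $\sigma$. If $B\cong R_{I_-}\pi$, then $J=I_-$ and $\pi'\cong\pi$.
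\end{proposition}

{\it Proof.} Consider a cuspidal component of a constant term of $D_1\varphi$. By Proposition \ref{commute} it has the exponents $\tau_j^{-x_j+1/2}$ for $j$ in some $J\subset I$. On the orthogonal factor it comes from the descent of a negative representation $A'$, whose parameter arises from that of $A$ by shortening the blocks in $J$ by two.

If $n_j=0$ for some $j\in J$, then $k(A')\le k_I-2$, and this descent vanishes by Lemma \ref{small}. Otherwise Lemma \ref{unram} and (A) fix the infinitesimal character of the component. A function of uniform moderate growth is zero if all its cuspidal components are \cite[I.3.4]{MW2}. Hence $D_1\varphi$ is finite under the centre of the enveloping algebra, and it is a negative automorphic form. Each summand $B$ has the parameter $\sum\tau_i[n_i+1]$ by Lemma \ref{unram}, so it is tight.

Let $J$ be the set occurring in the cuspidal support of $B$, and number it from $1$ to $r$. By Lemma \ref{order} there are irreducible representations $B=B_r,\dots,B_0=\pi'$ with $B_{j-1}\subset C_jB_j$ and $\pi'$ cuspidal. By Proposition \ref{commute}, $\pi'$ is not orthogonal to the descent of $C_JA$. The forms in $C_JA$ are limits of Eisenstein series induced from the $\tau_i$, $i\notin J$, and $\sigma$. So $\pi'$ has a nonzero period with $\sigma$, by (B).

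For the pair $\pi',\sigma$ the role of $I_-$ is played by $J$. Theorem \ref{necessity} gives $R_J\pi'\neq0$, and Lemma \ref{RC} b) gives $B_j=R_jB_{j-1}$ step by step.

Suppose that $B\cong R_{I_-}\pi$. By Corollary \ref{chain} b) we have $B=R_{I_-}\Sigma$ with $\Sigma\cong\pi$, so $J\supset I_-$. Interchanging the two representations gives $I_-\supset J$. Hence $\Sigma$ is cuspidal and equal to $\pi'$. \qed

\begin{lemma}\label{minus}
$C_{I_-}A=R_{I_+}\sigma$.
\end{lemma}

{\it Proof.} We treat the indices $r\in I$ in decreasing order. If $r\in I_-$, then $C_r$ removes $R_r$, as in the proof of Corollary \ref{chain}. If $r\in I_+$, then $R_r$ commutes with the remaining $C_j$ by Lemma \ref{RC} a). \qed

\medskip
We can now define the local condition. Let $\mathbf I_v$ be induced from the $\tau_{i,v}^{x_i}$, $i\in I$, and $\sigma_v$. Applying the integrations of Proposition \ref{double} over $F_v$ to $\omega_{I,v}$, we obtain a map $\Lambda_v:\mathbf I_v\to\sigma_v$. Let $\mathbf I_v^0$ consist of the vectors that are $K$-finite for $G_{V'}(F_v)$ and on which $-1\in G_{V'}(F_v)$ acts by the same sign as on $\mathbf J_v$. The \emph{local descent} $\cD_v$ is the space of functions
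$$g\mapsto\Lambda_v(gf),\qquad g\in G_{V'}(F_v),\quad f\in\mathbf I_v^0,$$
viewed as a module for the Hecke algebra of $G_{V'}(F_v)$.

We call $\pi_v$ and $\sigma_v$ \emph{compatible} if $B_v$ is nonzero and is a subquotient of $\cD_v$. This depends only on the \emph{local datum} at $v$, by which we mean $\psi_v,V_v,W_v,\pi_v,\sigma_v$ and the ordered family $(\tau_{i,v},m_i,n_i)$.

We have $\varepsilon=(-1_U)(-1_{V'})$, and automorphic central characters are trivial on $-1$. So $\varepsilon$ fixes $\bigotimes_S\mathbf I_v^0$. Let $\gamma_0\ne0$ be the limit of $\Delta_I\Gamma_I$. Proposition \ref{double} gives
\begin{equation}\label{main}
D_2\bigl(gD_1e_I(f)\bigr)=2\gamma_0\bigotimes_{v\in S}\Lambda_v(g_vf_v),\qquad f_v\in\mathbf I_v^0,\quad g\in G_{V'}(F_S).
\end{equation}
Thus $\bigotimes_S\cD_v$ is a quotient of the semisimple module $D_1e_I(\bigotimes_S\mathbf I^0_v)$. From now on $D_2$ is followed by the orthogonal projection to $\sigma$, which does not change \eqref{main}.

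\begin{theorem}\label{criterion}
Let $(M,N)$ be relevant. The following are equivalent.
\begin{itemize}
\item[a)] The period is nonzero on $\pi'\otimes\sigma$ for some cuspidal $\pi'\cong\pi$.
\item[b)] $L(M,N,0)\neq0$, and $\pi_v,\sigma_v$ are compatible for all $v$.
\item[c)] $L(M,N,0)\neq0$, and $\pi_v,\sigma_v$ are compatible for all $v\in S$.
\end{itemize}
\end{theorem}

{\it Proof.} Assume c). By Proposition \ref{exist} and \eqref{Blocal}, $R_{I_-}\pi$ is nonzero and isomorphic to $\bigotimes B_v$. By \eqref{main}, $D_1(A)$ has a summand $B$ that is spherical outside $S$ and has the components $B_v$ at $S$. Lemma \ref{unram} shows that $B\cong R_{I_-}\pi$, and Proposition \ref{structure} gives a).

Assume a), and take $S$ large. By local uniqueness we can choose the realization $\pi$ so that the period vanishes on all realizations orthogonal to it. By Theorem \ref{necessity} the $L$-value and $B=R_{I_-}\pi$ are nonzero.

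Let $c_-$ be the constant term that defines $C_{I_-}$. By Lemma \ref{minus}, Theorem \ref{necessity} and Proposition \ref{commute}, the component of $c_-D_1e_I(f)$ in $\pi$ is nonzero for some $f\in\bigotimes_S\mathbf I_v$. By (B) its components in the other realizations are always zero. It follows from Proposition \ref{structure} and \eqref{Blocal} that the $B$-isotypic part of $D_1(A)$ is $B$ itself, and that no other summand contributes to the component in $\pi$.

So $B_S$ occurs in $D_1e_I(\bigotimes_S\mathbf I_v^0)$. By Theorem \ref{necessity}, $D_2$ is nonzero on $B_S$. Now \eqref{main} shows that $B_v$ is a summand of $\cD_v$ for each $v\in S$. This proves b), which implies c). \qed

\medskip
To turn this proof into a formula, fix inner products on $\pi_v,\sigma_v$ whose products are the Petersson products. Let $b_v\ne0$ be a local form with the equivariance of the period. Let $\mathbf J_v^-$ be induced like $\mathbf J_v$, but with the opposite exponents. We consider three local maps.
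\begin{itemize}
\item $\mu_v:\mathbf J_v\to\mathbf J_v^-$ is the leading coefficient of the long intertwining operator.
\item $z_v^-:\mathbf J_v\to\sigma_v$ is the leading coefficient of the local integral of (B) for $(I_-,\pi)$, formed with $b_v$.
\item $z_v^+:\mathbf I_v\to\mathbf J_v^-$ is obtained as follows. Apply the intertwining operator that changes the signs of the $s_j$, $j\in I_-$, and moves them to the left. Then apply the local integral of (B) for $(I_+,\sigma)$, formed with $\bar b_v$. Take the leading coefficient and integrate as in Proposition \ref{commute}.
\end{itemize}
If $\cD_v$ is semisimple, let $\Lambda_v^B$ be the part of $\Lambda_v$ that belongs to its $B_v$-isotypic component. Suppose that all these maps are defined and that
\begin{equation}\label{av}
\Lambda_v^B=a_v\,z_v^-\circ\mu_v^{-1}\circ z_v^+\neq0\qquad\text{on }\mathbf I_v^0
\end{equation}
for a number $a_v$. We then put
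$$\alpha_v(\varphi_v,\varphi_v')=|a_v\kappa_v|\,|b_v(\varphi_v,\varphi_v')|^2,$$
where $\kappa_v$ is the nonzero product of local $L$- and $\epsilon$-factors specified at the end of the proof below. In all other cases we put $\alpha_v=0$. The form $\alpha_v$ does not depend on the choice of $b_v$. It is determined by the local datum, the inner products and the measures at $v$.

\begin{theorem}\label{formula}
Let $(M,N)$ be relevant and $S$ sufficiently large. Let $\iota$ run over isometric embeddings that decompose the $\pi$-isotypic cusp forms orthogonally. Then for pure tensors $\varphi\in\pi_S$ and $\varphi'\in\sigma_S$,
$$\sum_\iota|\cP(\iota\varphi,\varphi')|^2=2^{1-\beta}\,|\cL(M,N)|\prod_{v\in S}\alpha_v(\varphi_v,\varphi'_v).$$
\end{theorem}

{\it Proof.} If $\alpha_v\neq0$, then $\pi_v,\sigma_v$ are compatible. So if all periods vanish, the right side vanishes by Theorem \ref{criterion}. Otherwise we choose $\pi$ and $B$ as in the last proof and write $\cP=\lambda\bigotimes_Sb_v$ on $\pi_S\otimes\sigma_S$. The left side is then $|\lambda|^2\prod_S|b_v|^2$.

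Let $\Phi=e_{I_-}(f')$ be the component of $D_1e_I(f)$ in $B$. We have
\begin{align*}
c_-\Phi&=\bar\lambda\,\gamma_1\gamma_2\,(\textstyle\bigotimes z_v^+)(f),&
c_-\Phi&=\gamma_3\,(\textstyle\bigotimes\mu_v)(f'),\\
D_2\Phi&=\lambda\,\gamma_4\,(\textstyle\bigotimes z_v^-)(f'),&
D_2\Phi&=2\gamma_0\,(\textstyle\bigotimes\Lambda_v^B)(f).
\end{align*}
Here $\gamma_1,\gamma_3$ are the leading coefficients of the Gindikin--Karpelevich factors outside $S$ of the intertwining operators in $z_v^+$ and $\mu_v$. The numbers $\gamma_2,\gamma_4$ are the leading coefficients of \eqref{RS} for $(I_+,\sigma)$ and $(I_-,\pi)$.

Indeed, the last identity follows from \eqref{main}. Each of the other three comes from an Euler product whose limit exists for all data and is nonzero for some, as we have seen. Each local factor therefore attains a least valuation, and the limit is the product of the leading coefficients. Since $c_-$ is injective on $B$, the four identities give \eqref{av} for all $v\in S$, and
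$$|\lambda|^2=2\,\frac{\gamma_0\gamma_3}{\gamma_1\gamma_2\gamma_4}\prod_{v\in S}a_v .$$

It remains to evaluate the quotient. For $a<b$ put $p=x_a+x_b$ and $t=x_a-x_b$, and let $[y]$ be the absolute value of the leading coefficient of $L^S_{ab}$ at $y$. By \eqref{Gamma} the pair contributes $[1+t]/([p][p+1])$ to $|\gamma_0|$. Its other contributions depend on the signs of $a$ and $b$:
$$\renewcommand{\arraystretch}{1.8}
\begin{array}{c|cccc|c}
&|\gamma_1|&|\gamma_2|&|\gamma_3|&|\gamma_4|&\text{quotient}\\ \hline
++&1&\frac{[1+t]}{[p+1]}&1&1&\frac1{[p]}\\
+-&\frac{[-t]}{[p+1]}&\frac1{[p]}&\frac{[-t]}{[p]}&\frac1{[p]}&[1+t]\\
-+&\frac{[1+t]}{[p+1]}&\frac1{[p]}&\frac{[t]}{[p]}&\frac1{[p]}&[t]\\
--&\frac{[1+t][-t]}{[p][p+1]}&1&\frac{[1+t][-t]}{[p-1][p]}&\frac{[1+t]}{[p]}&\frac1{[p-1]}
\end{array}$$
We have $x_i=h_i/2$ on $I_+$ and $x_j=(h_j+1)/2$ on $I_-$. So the last column lists the factors of \eqref{Lvalue} that involve two indices, in the third row after the functional equation $t\mapsto1-t$.

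A single index $i\in I_+$ contributes the value at $s=h_i/2$ of
$$L^S(2s,\tau_i,\wedge^2)\big/L^S(s+\tfrac{h_i}2,\tau_i\times\tau_i).$$
This is $L^S(h_i,\tau_i,\Sym^2)^{-1}$ if $h_i>1$. If $h_i=1$, both functions have a pole, and the value is half of that. An index in $I_-$ contributes the same with $\wedge^2$ and $\Sym^2$ interchanged.

So the quotient has absolute value $2^{-\beta}|\cL(M,N)|\prod_S|\kappa_v|$. Here $\kappa_v$ collects the leading coefficients of the Euler factors at $v$ needed to complete these $L$-functions, and the $\epsilon$-factors at $v$ from the third row. \qed

\begin{corollary}
Let $(M,N)$ be relevant. Suppose that for each $v\in S$ the local datum at $v$ also arises from some pair of cuspidal representations with nonzero period, over any number field. Then $\sigma$ has a nonzero period with some realization of $\pi$ if and only if $L(\frac12,\tau_i\times\tau_j)\neq0$ for all $i\in I_+$ and $j\in I_-$ of equal height.
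\end{corollary}

{\it Proof.} Apply Theorem \ref{criterion} first to the auxiliary pairs and then to $\pi,\sigma$. \qed

\begin{remark}
\begin{itemize}
\item[a)] For generic parameters all heights are $1$, and $\beta$ is the total number of summands of $M$ and $N$. Then $\cL(M,N)$ is the central value divided by the two adjoint $L$-values at $1$. Theorem \ref{formula} has in this case the shape conjectured in \cite{II,Liu}, in every corank.
\item[b)] Let $\dim V=5$ and $\dim W=4$. For a Yoshida lifting of $g_1,g_2$ we have $M=g_1+g_2$, and we take $N=f_1\boxtimes f_2$. The numerator of \eqref{Lvalue} is the product of the two triple product $L$-values found in \cite{BFS}. The denominator contains their value $L(1,M,\Sym^2)$.
\item[c)] For the Saito--Kurokawa lifting of $g$ we have $M=g+1[2]$, and relevance requires $N$ to contain the trivial character. For forms of level one this means $f_1=f_2=f$. Then
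$$\cL(M,N)=\frac{L(\frac12,g\times\Sym^2f)}{L(2,\mathbf 1)\,L(1,g,\Sym^2)\,L(\frac32,g)},$$
in agreement with Ichino's formula \cite{Ic}.
\end{itemize}
\end{remark}

\end{document}
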